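\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}

\title{Lifting Scalar Concentration Inequalities\\ to Sums of Dependent Random Matrices}
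\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a scalar Chernoff bound implies a matrix Bernstein inequality, with no assumption on the form of the dependence. Suppose that every linear statistic of a nonnegative random vector with $N$ coordinates obeys the Chernoff moment generating function bound. Then every sum of $d\times d$ Hermitian matrices weighted by this vector obeys the matrix Bernstein inequality of the independent case, with $\log d$ multiplied by $(\log\log N)^4$. The variance proxy is the norm of a sum, and the tail is governed by the weak variance. If only the scalar Bernstein inequality is assumed, the same conclusion holds with the factor $\log N$. In that case we show that a factor of roughly $\sqrt{\log N}$ is unavoidable, even when $N$ is polynomial in $d$. The proof combines generic chaining with maximum-entropy nets of quantum states and an iterated sample compression argument.
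\end{abstract}

\section{Introduction}

Concentration inequalities for dependent sums tend to be proved twice. The scalar inequality comes first. Its matrix analogue, modeled on the theory for independent summands \cite{AW,Oliveira,Tropp}, comes later and needs a new argument.

For random walks on expanders, the matrix analogue is due to Garg et al.\ \cite{GLSS}. Neeman, Shi and Ward \cite{NSW} extended it to general Markov chains with a spectral gap and added a Bernstein form. For random sets with negative or weak dependence, it was obtained in \cite{KS,KKS,Ercan}. Each of these proofs returns to the structure of the process, and the result can be weaker than in the independent case. For example, the variance proxy in \cite{NSW} is a sum of norms. The authors ask for the norm of the sum, and expect that this requires leaving spectral methods behind. They also point to a reduction in \cite{GLSS} as evidence that the passage from scalars to matrices is a general phenomenon.

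We ask whether the second proof is needed at all. Let $\nu\in[0,\infty)^N$ be a random vector with mean $\mu$, and consider
\[
S=\sum_{i=1}^N(\nu_i-\mu_i)A_i
\]
for fixed Hermitian $d\times d$ matrices $A_i$. We assume only a bound on the moment generating functions of the scalar statistics $\sum_i f_i\nu_i$. Our main result (Theorem \ref{thm:chernoff}) is that the Chernoff bound for these statistics gives
\[
\E\norm{S}\lesssim\Big\lVert\sum_i\mu_iA_i^2\Big\rVert^{1/2}\sqrt{L\log 2d}+\max_i\norm{A_i}\,L\log 2d,\qquad L=(\log\log 16N)^4,
\]
together with a tail bound in which $L$ does not multiply the deviation. We use no Markov property, no information on conditional distributions, and no bound on the ranks of the $A_i$. With $L=1$ this would be the matrix Bernstein inequality for independent summands.

It matters which scalar inequality is assumed. Under the weaker Bernstein bound we obtain $L=\log 2N$ (Theorem \ref{thm:bernstein}), and a power of $\log N$ is then necessary (Theorem \ref{thm:lower}). Together, the three theorems show that the price of lifting a scalar inequality is polynomial in $\log N$ for Bernstein's inequality, and at most polynomial in $\log\log N$ for Chernoff's.

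As consequences, entropy contraction and entropic independence imply matrix concentration with no hypothesis on pinnings. Markov chains on finite state spaces satisfy a matrix Bernstein inequality with the norm-of-sum variance, up to the factor $L$. Section \ref{sec:application} gives applications to spectral approximation and to Cayley graphs. We do not remove the factor $L$ from the main theorem, and we do not know whether this is possible.

\subsection{Related work}

Earlier matrix inequalities for dependent sums each use a particular structure. For Markov chains, \cite{GLSS,NSW,Kachaiev} use a multi-matrix Golden--Thompson inequality. Sharper variance proxies are known under $\psi$-mixing \cite{VWS} and under geometric ergodicity \cite{PXZ}, and time-inhomogeneous chains are treated in \cite{Zanetti}. For random sets, \cite{KS} treats strongly Rayleigh measures, \cite{KKS} treats $\ell_\infty$-independent measures, and \cite{Ercan} treats Lorentzian laws. These three hypotheses are stable under conditioning, and the proofs depend on that stability. Functional inequalities provide another route \cite{HT1,HT2}. The reduction in \cite{GLSS} applies to general normed spaces, but it is specific to expander walks and loses the square of the mixing time.

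The closest general principle is Talagrand's comparison theorem \cite{Talagrand}. It lifts a subgaussian bound on the linear statistics to a bound on any norm. However, a sparse vector is subgaussian only with a variance proxy much larger than its true variance, so this does not give the inequalities above. The decomposition theorems of \cite{BL,BM} and the selector theorem \cite{PP} describe suprema of independent sparse processes, and the latter also gives comparisons for spread random sets. Section \ref{sec:discussion} shows that the Chernoff bound does not allow a comparison with independent sampling for general convex functionals. Our theorem must therefore use properties of matrices.

Our method borrows several ideas. Splitting a process into a chaining part and a positive part is the theme of \cite{BL,BM}. Controlling a chain through a convex potential follows van Handel \cite{vH}, and approximation with a relative error in each coordinate is in the spirit of Haviv and Regev \cite{HR}. Describing a quantum state by the few measurements on which a learner errs is due to Aaronson \cite{Aaronson}, and the relative entropy analysis comes from \cite{TRW,ACHKN}. Paying for each sample by its mutual information appears in Jain and Zhang \cite{JZ}. The main new step is to iterate the compression on posterior means, so that the Chernoff bound halves the cost of a description in every round. The lower bound adapts the hidden matching problem \cite{BJK} and its Fourier analysis in \cite{GKKRW}. The link between matrix samplers and extractors against quantum side information is developed in \cite{CW}.

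\section{Main Results}\label{sec:results}

All results are stated in the following setting. We write $\inner{f}{x}=\sum_if_ix_i$ and $\norm{f}_\mu^2=\sum_i\mu_if_i^2$, and apply functions to vectors entrywise.

\begin{assumption}\label{ass:setting}
$\nu$ is a random vector in $[0,\infty)^N$, $N\ge2$, with mean $\mu$, and $A_1,\dots,A_N$ are Hermitian $d\times d$ matrices. Set $S=\sum_i(\nu_i-\mu_i)A_i$ and
\[
R=\max_i\norm{A_i},\qquad \sigma^2=\Big\lVert\sum_i\mu_iA_i^2\Big\rVert,\qquad \sigma_*^2=\max_{\norm{v}=1}\sum_i\mu_i\inner{v}{A_iv}^2 .
\]
\end{assumption}

\begin{assumption}[Scalar Chernoff]\label{ass:chernoff}
For some $\kappa>0$ and all $f\in\R^N$,
\[
\E\exp\big(\inner{f}{\nu}/\kappa\big)\le\exp\big(\inner{e^f-1}{\mu}/\kappa\big).
\]
\end{assumption}

\begin{assumption}[Scalar Bernstein]\label{ass:bernstein}
For some $\kappa>0$ and all $f\in[-1,1]^N$,
\[
\E\exp\big(\inner{f}{\nu-\mu}/\kappa\big)\le\exp\big(\norm{f}_\mu^2/\kappa\big).
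\]
\end{assumption}

The parameter $\kappa$ measures dependence. Independent Bernoulli or Poisson coordinates satisfy Assumption \ref{ass:chernoff} with $\kappa=1$. Assumption \ref{ass:chernoff} implies Assumption \ref{ass:bernstein}, because $e^x-1-x\le x^2$ on $[-1,1]$. A sum $\sum_jF_j(s_j)$ of matrix functions of finitely valued random variables fits the setting, with $\nu_{(j,x)}=\mathbf 1\{s_j=x\}$. Note that $\sigma_*\le\sigma$.

\begin{theorem}[Matrix Bernstein from Scalar Chernoff]\label{thm:chernoff}
Suppose that Assumptions \ref{ass:setting} and \ref{ass:chernoff} hold, and let $L=(\log\log16N)^4$. Then for every $u\ge1$, with probability at least $1-e^{-u}$,
\begin{equation}\label{eq:main}
\norm{S}\le C\Big(\sigma\sqrt{\kappa L\log2d}+\kappa RL\log 2d+\sigma_*\sqrt{\kappa u}+\kappa Ru\Big),
\end{equation}
where $C$ is an absolute constant.
\end{theorem}

For independent coordinates, \eqref{eq:main} with $L=\kappa=1$ is the bound that follows from the matrix Bernstein inequality and Talagrand's concentration inequality. The last two terms are those of the scalar Bernstein inequality in the worst fixed direction $v$.

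\begin{theorem}[Matrix Bernstein from Scalar Bernstein]\label{thm:bernstein}
Under Assumptions \ref{ass:setting} and \ref{ass:bernstein}, the conclusion of Theorem \ref{thm:chernoff} holds with $L=\log2N$.
\end{theorem}

The next result shows that the two scalar hypotheses have different consequences for matrices.

\begin{theorem}[Lower Bound under Scalar Bernstein]\label{thm:lower}
There is an absolute constant $c>0$ with the following property. For every sufficiently large integer $m$ there is an instance of Assumptions \ref{ass:setting} and \ref{ass:bernstein} with $\kappa=1$, $d=(2m^2)^m$ and $2^m\le N\le d^3$, in which
\[
R\le1,\qquad\sigma^2\le cm^{3/2},\qquad \norm{S}\ge \tfrac12cm^{3/2}\quad\text{always}.
\]
For these instances, \eqref{eq:main} forces $L$ to be at least a constant multiple of $\sqrt{\log N}/(\log\log N)^{3/2}$.
\end{theorem}

We record two ways in which the assumptions arise. Their proofs, and that of Theorem \ref{thm:lower}, are in Appendix \ref{app:results}. Write $\KL$ for the Kullback--Leibler divergence.

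\begin{corollary}[Entropy Contraction]\label{cor:contraction}
Let $X$ have law $P$ on a finite set, and let $K$ be a Markov kernel from that set to $[N]$. Suppose that $\KL(QK\Vert PK)\le\kappa\KL(Q\Vert P)$ for every law $Q$. Then Theorem \ref{thm:chernoff} applies to $\nu=K(X,\cdot)$.

In particular, let $U$ be a random $k$-element subset of $[N]$ that is entropically independent with constant $\kappa$ \cite{AJKPV}. This means that choosing a uniform element of $U$ contracts divergence by the factor $\kappa/k$. Then Theorem \ref{thm:chernoff} applies to $\nu=\mathbf 1_U$ with parameter $\kappa$.
\end{corollary}

\begin{corollary}[Markov Chains]\label{cor:markov}
Let $s_1,\dots,s_n$ be a stationary Markov chain on a finite set $\cX$, $|\cX|\ge2$, with kernel $P$ and law $\pi$. Let $F_j$ map $\cX$ to Hermitian $d\times d$ matrices, and set $S=\sum_j(F_j(s_j)-\E_\pi F_j)$. Then \eqref{eq:main} holds with
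\[
R=\max_{j,x}\norm{F_j(x)},\qquad\sigma^2=\Big\lVert\sum_j\E_\pi F_j^2\Big\rVert,\qquad\sigma_*^2=\max_{\norm v=1}\sum_j\E_\pi\inner{v}{F_jv}^2
\]
in each of the following cases.
\begin{enumerate}
\item $P$ has norm at most $\lambda<1$ on the mean-zero functions in $L^2(\pi)$. Here $\kappa=20/(1-\lambda)$ and $L=\log(2n|\cX|)$.
\item $\norm{P}_{L^p(\pi)\to L^q(\pi)}\le1$ for some $1\le p<q$. Here $\kappa=(1/p-1/q)^{-1}$ and $L=(\log\log(16n|\cX|))^4$.
\end{enumerate}
\end{corollary}

\begin{remark}
The bound of \cite{NSW} has variance proxy $\sum_j\norm{\E_\pi F_j^2}$, which can exceed $\sigma^2$ by a factor of $\min(n,d)$. On the other hand, that bound does not depend on $|\cX|$, so neither result contains the other. Theorem \ref{thm:lower} shows that a bound free of the size of the ground set cannot be deduced from the scalar Bernstein inequality alone.
\end{remark}

\subsection{Roadmap}

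We write $\norm S$ as a maximum of scalar statistics $\inner{t^\rho}{\nu-\mu}$, where $\rho$ ranges over quantum states and $t^\rho_i=\tr(\rho A_i)$. A chaining argument with the scalar Bernstein inequality needs approximations of $t^\rho$ that have about $2^k$ bits at level $k$. They must be accurate in $\norm{\cdot}_\mu$, and also uniformly accurate outside an exceptional set of $\nu$-mass about $2^k$. The majorizing measure theorem supplies the first kind of accuracy. The second is the difficulty, because we know so little about $\nu$.

In Section \ref{sec:starting} we build nets that are accurate in every coordinate, by repeatedly correcting a maximum-entropy state. Each correction names a coordinate and so costs $\log N$ bits. This is enough for Theorem \ref{thm:bernstein}.

In Section \ref{sec:exceptional} we reduce that cost under Assumption \ref{ass:chernoff}. We describe an exceptional set by a few samples from $\nu$, replace $\nu$ by its posterior mean given the description, and repeat. The Chernoff bound limits how concentrated a posterior mean can be, and this makes the next description half as expensive. After about $\log\log N$ rounds the factor $\log N$ is gone.

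Section \ref{sec:final} carries out the chaining and proves Theorems \ref{thm:chernoff} and \ref{thm:bernstein}.

\section{Preliminaries}\label{sec:preliminaries}

\subsection{Notation}

We write $x\lesssim y$ if $x\le Cy$ for an absolute constant $C$, whose value may change from line to line. Logarithms are natural, and $\log_+=\max(\log,0)$. For $x\in[0,\infty)^N$ and $U\subseteq[N]$, let $x(U)=\sum_{i\in U}x_i$. The vector $[f]_\tau$ is obtained by truncating the entries of $f$ to $[-\tau,\tau]$. Mutual information is denoted by $I(\cdot\,;\cdot)$. The lemmas of this section are standard, and we prove them in Appendix \ref{app:preliminaries}.

\subsection{Relative entropy of states}

A \emph{state} is a positive definite matrix of trace one. The relative entropy $D(a\Vert b)=\tr a(\log a-\log b)$ of two states is nonnegative and strictly convex in $a$.

\begin{lemma}\label{lem:entropy}
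Let $a$ and $b$ be states.
\begin{enumerate}
\item Let $B$ be Hermitian with $\norm B\le1$. Suppose that $0\le\delta\le|\tr(a-b)B|$, $x\ge\tr(bB^2)$ and $x>0$. Then
\[
D(a\Vert b)\ge\frac\delta2\log\Big(1+\frac\delta x\Big)\ge\frac{\delta^2}{2x+\delta}.
\]
\item Let $b'$ minimize $D(\cdot\Vert b)$ over a compact convex set of states that contains $a$. Then $D(a\Vert b)\ge D(a\Vert b')+D(b'\Vert b)$.
\end{enumerate}
\end{lemma}

\subsection{Consequences of the scalar bounds}

Let $h=(\nu-2\mu)_+$. Thus $h\le\nu$ and $\nu+\mu\le3\mu+h$.

\begin{lemma}\label{lem:scalar}
Suppose that Assumption \ref{ass:bernstein} holds with $\kappa=1$. For $f\in\R^N$ and $s>0$,
\[
\Pr\big(\inner{f}{\nu-\mu}>2\sqrt s\norm f_\mu+s\norm f_\infty\big)\le e^{-s},\qquad\Pr\big(h([N])>2(N+s)\big)\le e^{-s}.
\]
\end{lemma}

For $\mu$ with positive entries, the Chernoff bound is dual to the Poisson rate function
\begin{equation}\label{eq:rate}
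H(x)=\sum_i\Big(x_i\log\frac{x_i}{\mu_i}-x_i+\mu_i\Big)=\sup_{f\in\R^N}\big\{\inner fx-\inner{e^f-1}{\mu}\big\}.
\end{equation}
Call a random vector $\xi\in[0,\infty)^N$ \emph{$u$-Chernoff} if $\E e^{\inner f\xi}\le\exp(u+\inner{e^f-1}{\mu})$ for all $f\in\R^N$. We do not require $\xi$ to have mean $\mu$.

\begin{lemma}\label{lem:information}
Let $\xi$ be $u$-Chernoff, and let $Z$ be a finitely valued random variable on the same probability space. Then $\xi'=\E[\xi\mid Z]$ is $u$-Chernoff, and $\E H(\xi')\le I(\xi;Z)+u$.
\end{lemma}

\subsection{Majorizing measures}

We use Talagrand's theorem \cite[Theorem 2.10.1]{Talagrand} in the following form.

\begin{theorem}[Majorizing measures]\label{thm:mmt}
Let $\rho\mapsto t^\rho$ be a bounded map from a set $\cD$ to $\R^N$, and let $g_1,\dots,g_N$ be independent standard Gaussians. There are nested partitions $\cP_k$ of $\cD$, $k\ge0$, with $|\cP_k|\le2^{2^k}$, such that
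\[
\sup_{\rho\in\cD}\sum_{k\ge0}2^{k/2}\varepsilon_k(\rho)\lesssim\E\sup_{\rho\in\cD}\sum_ig_i\sqrt{\mu_i}\,t_i^\rho.
\]
Here $\varepsilon_k(\rho)$ is the $\norm\cdot_\mu$-diameter of the image of the cell of $\cP_k$ that contains $\rho$.
\end{theorem}

\section{Starting point}\label{sec:starting}

Dividing $\nu$ by $\kappa$ and the matrices by $R$, we assume from now on that $\kappa=1$ and $\norm{A_i}\le1$. We may also assume that $\sigma>0$ and that every $\mu_i$ is positive: delete the other coordinates and keep $N$ as an upper bound. Replace each $A_i$ by $A_i\oplus(-A_i)$. This leaves $\norm S$, $\sigma$ and $\sigma_*$ unchanged, and makes the spectrum of $S$ symmetric. Let
\[
\chi=\log 2d,\qquad\cD=\Big\{\rho\text{ a state of size }2d:\ \rho\succeq\frac I{4d}\Big\},\qquad t_i^\rho=\tr(\rho A_i),\qquad w_i^\rho=\tr(\rho A_i^2).
\]
The set $\cD$ is compact and convex. Since $\tr S=0$,
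\begin{equation}\label{eq:variational}
\norm S=2\max_{\rho\in\cD}\inner{t^\rho}{\nu-\mu}.
\end{equation}
Every state satisfies $\norm{t^\rho}_\infty\le1$, $\norm{t^\rho}_\mu\le\sigma_*$ and $\inner{w^\rho}{\mu}\le\sigma^2$.

Let $\ell=2^J$ be the least power of two with $\ell\ge\log(8N^2+1)$. Then $J\ge2$, $\ell\lesssim\log2N$ and $J\lesssim\log\log16N$. The following lemma is deterministic and does not involve $\nu$.

\begin{lemma}[Nets of states]\label{lem:nets}
There are sets $\cN_k\subset\cD$, $k\ge0$, with $|\cN_k|\le\exp(2^{k+2})$, with the following property. Every $\rho\in\cD$ admits states $b_k\in\cN_k$ and numbers $\varepsilon_k,e_k\ge0$ and $\eta_k>0$ such that:
\begin{enumerate}
\item $\norm{t^\rho-t^{b_k}}_\mu\le\varepsilon_k$ and $\norm{t^{b_j}-t^{b_k}}_\mu\le\varepsilon_k$ for $j\ge k$, and $\sum_k2^{k/2}\varepsilon_k\lesssim\sigma\sqrt\chi$.
\item $e_0\le e_1\le\dots\le\chi$, and $D(b_j\Vert b_k)\le e_j-e_k$ for $j\ge k$.
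\item If $2^k\le N\ell$, then for every $i$,
\[
|t_i^\rho-t_i^{b_k}|\le4\sqrt{\eta_kw_i^\rho}+12\eta_k,\qquad w_i^{b_k}\le2w_i^\rho+12\eta_k.
\]
Moreover, $\sum_{k:\,2^k\le N\ell}2^k\eta_k\lesssim\ell\chi$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the matrix Gaussian series bound \cite[Theorem 4.1.1]{Tropp}, the expectation in Theorem \ref{thm:mmt} is at most $\sigma\sqrt{2\chi}$. Fix the partitions given by that theorem, and let $\varepsilon_k=\varepsilon_k(\rho)$.

We maintain a compact convex set $\cC$ that contains $\rho$, starting from $\cC=\cD$. The \emph{current state} $b$ is the minimizer of $e(\cdot)=D(\cdot\Vert I/2d)$ over $\cC$. Note that $0\le e\le\chi$.

A \emph{move} is a pair $(B,s)$ with $B\in\{\pm A_i,\pm A_i^2:i\in[N]\}$ and $s\in\{1/N,2/N,\dots,2\}$. There are at most $8N^2$ moves. A move is \emph{legal} if $\tr(\rho-b)B\ge s$, and its \emph{gain} is $s^2/(2\tr(bB^2)+s)$. A \emph{step} selects a legal move of largest gain and intersects $\cC$ with $\{a:\tr(a-b)B\ge s\}$. If no move is legal, the step does nothing and has gain zero. By the two parts of Lemma \ref{lem:entropy}, a step increases $e(b)$ by at least its gain. Shrinking $\cC$ never decreases $e(b)$, so the gains sum to at most $\chi$.

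We proceed in levels $k=0,1,\dots$. At level $k$ we first intersect $\cC$ with the closed convex hull of the cell of $\cP_k$ that contains $\rho$. If $\ell\le2^k\le N\ell$, we then make $2^k/\ell$ steps. In that case, let $g_k$ be the smallest gain among these steps, and let $b_k$ be the current state just before a step with gain $g_k$. At the other levels, let $b_k$ be the current state and put $g_k=1$. Set $e_k=e(b_k)$ and $\eta_k=g_k+1/N$.

The state $b_k$ is determined by the cell of $\cP_k$ and by the list of earlier steps. This list has length at most $2^{k+1}/\ell$, and each entry has at most $8N^2+1\le e^\ell$ possible values. So, as $\rho$ varies, $b_k$ takes at most $2^{2^k}\cdot2\exp(2^{k+1})\le\exp(2^{k+2})$ values. These values form $\cN_k$.

Part (1) holds because $\rho$ and all $b_j$ with $j\ge k$ lie in the closed convex hull of a cell of diameter $\varepsilon_k$. Part (2) follows from Lemma \ref{lem:entropy}(2), because $b_j$ lies in the set over which $b_k$ minimizes $e$.

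For part (3), the bound on the total gain gives $\sum_{\ell\le2^k\le N\ell}2^kg_k\le\ell\chi$. Hence $\sum_{2^k\le N\ell}2^k\eta_k\le\ell\chi+3\ell$. The coordinatewise bounds are trivial when $2^k<\ell$, since then $\eta_k\ge1$. Otherwise, let $B$ be $A_i$ or $A_i^2$, so that $\tr(b_kB^2)\le w_i^{b_k}$, and let $\delta=|\tr(\rho-b_k)B|$. If $\delta\ge1/N$, then one of the moves $(\pm B,s)$ with $s\ge\delta/2$ is legal at $b_k$. Its gain is at most $g_k$, so $s\le(2g_kw_i^{b_k})^{1/2}+g_k$. Whether or not $\delta\ge1/N$, we obtain
\[
\delta\le\sqrt{8\eta_kw_i^{b_k}}+2\eta_k.
\]
For $B=A_i^2$ this gives $w_i^{b_k}\le w_i^\rho+\frac12w_i^{b_k}+6\eta_k$, which is the second bound. Substituting it into the case $B=A_i$ gives the first.
\end{proof}

\section{Bounding the exceptional mass}\label{sec:exceptional}

This section contains the only use of Assumption \ref{ass:chernoff}. Consider a small relative entropy ball around a state $b$. We bound the $\nu$-mass of the coordinates on which some state in the ball differs from $b$. The $\mu$-mass of such a set will be $O(m)$. A union bound over the sets would pay $\log N$ for each coordinate used to describe one of them, and we must avoid this cost.

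\begin{lemma}\label{lem:exceptional}
Suppose that Assumption \ref{ass:chernoff} holds with $\kappa=1$. Fix $b\in\cD$, $m\ge1$ and $0<r\le\theta$, and suppose that $w:=\theta^2/r\ge\sigma^2/(\ell m)$. Define
\[
\cK=\Big\{a\in\cD:\ D(a\Vert b)\le\frac{mr}{J^3},\ \ \norm{t^a-t^b}_\mu\le\theta\sqrt m\Big\},\qquad E(a)=\big\{i:\ |t_i^a-t_i^b|>\theta,\ w_i^a\le w\big\}.
\]
Then for every $u>0$,
\[
\Pr\Big(\max_{a\in\cK}\nu(E(a))>C(m+u)\Big)\le e^{-u}.
\]
\end{lemma}

\begin{proof}
The set $\cK$ is compact and convex and contains $b$. For $0\le j\le J$, enlarge $E(a)=E_0(a)$ to
\[
E_j(a)=\Big\{i:\ |t_i^a-t_i^b|>\theta\Big(1-\frac j{2J}\Big),\ \ w_i^a\le w\Big(1+\frac jJ\Big)\Big\}.
\]
By Chebyshev's inequality,
\begin{equation}\label{eq:small}
\mu(E_j(a))\le4m\qquad(a\in\cK,\ 0\le j\le J).
\end{equation}

Suppose that the event $\{\max_{a\in\cK}\nu(E(a))>y\}$ has probability at least $e^{-u}$. It suffices to show that $y\lesssim m+u$. Let $\nu^0$ have the law of $\nu$ conditioned on this event. Then $\nu^0$ is $u$-Chernoff. There are only finitely many sets $E(a)$, so we can choose a finitely valued $a_0\in\cK$, as a function of $\nu^0$, with $\nu^0(E_0(a_0))>y$. We will construct random pairs $(\nu^j,a_j)$, $1\le j\le J$, in which $\nu^j$ is $u$-Chernoff and $a_j\in\cK$. Put $m_1=200m/J$.

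\medskip\noindent\emph{One round of compression.}
Given $(\nu^j,a_j)$ with $j<J$, we generate a transcript $Z$ as follows. We keep a hypothesis $a\in\cK$, initially equal to $b$. Let
\[
U=E_j(a_j)\setminus E_{j+1}(a).
\]
If $\nu^j(U)\le m_1$, stop. Otherwise draw $i\in U$ with probability $\nu^j_i/\nu^j(U)$, and let $x=w_i^a$. There are two cases.
\begin{itemize}
\item If $x>w(1+(j+1)/J)$, then $w_i^{a_j}\le(1-\frac1{2J})x$. Record $(i,0)$, and let
\[
\mathcal H=\big\{a':w_i^{a'}\le(1-\tfrac1{2J})x\big\}.
\]
\item Otherwise $x\le2w$. Since $i\notin E_{j+1}(a)$, we have $|t_i^a-t_i^b|\le\theta(1-\frac{j+1}{2J})$, and hence $\pm(t_i^{a_j}-t_i^a)>\theta/(2J)$ for one sign. Record $(i,\pm)$, and let
\[
\mathcal H=\big\{a':\pm(t_i^{a'}-t_i^a)\ge\tfrac\theta{2J}\big\}.
\]
\end{itemize}
In both cases $x>0$ and $a_j\in\cK\cap\mathcal H$. Replace $a$ by the minimizer $a^+$ of $D(\cdot\Vert a)$ over $\cK\cap\mathcal H$, and repeat. The transcript $Z$ is the list of recorded pairs. The hypothesis at each stage is a function of the pairs recorded so far.

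We claim that every step satisfies
\begin{equation}\label{eq:progress}
D(a^+\Vert a)\ge\frac r{32J^2}\log\Big(2+\frac wx\Big).
\end{equation}
In the first case, apply Lemma \ref{lem:entropy}(1) to $B=A_i^2$ with $\delta=x/(2J)$. This gives $D(a^+\Vert a)\ge x/(10J^2)$, and \eqref{eq:progress} follows because $x>w\ge r$. In the second case, apply it to $B=A_i$ with $\delta=\theta/(2J)$, and put $s=\delta/(2w)=r/(4J\theta)\le1$. By concavity of the logarithm and the bound $w/x\ge1/2$,
\[
D(a^+\Vert a)\ge\frac\delta2\log\Big(1+s\,\frac{2w}x\Big)\ge\frac{\delta s}2\log\Big(1+\frac{2w}x\Big)\ge\frac{\delta s}4\log\Big(2+\frac wx\Big).
\]
This is \eqref{eq:progress}.

By Lemma \ref{lem:entropy}(2), each step decreases $D(a_j\Vert a)$ by at least $D(a^+\Vert a)$. The initial value is at most $mr/J^3$. Therefore every run satisfies
\begin{equation}\label{eq:budget}
\sum_{\text{steps}}\log\Big(2+\frac wx\Big)\le\frac{32m}J,\qquad\text{number of steps}\le\frac{50m}J=\frac{m_1}4.
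\end{equation}
In particular, the procedure stops and $Z$ is finitely valued. Let $a_{j+1}$ be the final hypothesis, and let $\nu^{j+1}=\E[\nu^j\mid Z]$. This vector is $u$-Chernoff by Lemma \ref{lem:information}. Since $a_{j+1}$ is a function of $Z$, the stopping rule gives
\begin{equation}\label{eq:retain}
\E\,\nu^{j+1}(E_{j+1}(a_{j+1}))=\E\,\nu^j(E_{j+1}(a_{j+1}))\ge\E\,\nu^j(E_j(a_j))-m_1.
\end{equation}

\medskip\noindent\emph{The information in a transcript.}
Write $H_j=\E H(\nu^j)$. By \eqref{eq:budget}, there are at most $2(3N)^{50m/J}$ transcripts. Applying Lemma \ref{lem:information} in the first round gives
\begin{equation}\label{eq:first}
H_1\le51m\ell+u.
\end{equation}

In the later rounds we use a better bound. For every subprobability measure $Q$ on transcripts,
\[
I(\nu^j;Z)\le I((\nu^j,a_j);Z)\le\E\log\frac{\Pr(Z\mid\nu^j,a_j)}{Q(Z)}.
\]
Define $Q$ sequentially. When the hypothesis is $a$, it stops with probability $1/2$. For each $i$, it records each of the three pairs $(i,0),(i,+),(i,-)$ with probability $\mu_iw_i^a/(6\sigma^2)$. Pairs for which $\cK\cap\mathcal H$ is empty are discarded. This defines a subprobability measure because $\inner{w^a}{\mu}\le\sigma^2$.

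Stopping contributes $\log2$ to the logarithm above. A step that draws $i$ contributes at most
\[
\log\frac{\nu_i^j}{\mu_i}+\log\frac{6\sigma^2}{m_1x}\le\log_+\frac{\nu_i^j}{\mu_i}+\log(\ell J)+\log\Big(2+\frac wx\Big),
\]
where we used $\sigma^2\le\ell mw$. Since $\log(\ell J)\le2J$, \eqref{eq:budget} shows that the last two terms sum to at most $132m$ over all steps.

For the first term, use the inequality $z\log_+z\le2(z\log z-z+1)+1$, valid for $z\ge0$, together with \eqref{eq:small}. Given $(\nu^j,a_j)$ and the earlier steps, the expected value of this term is at most
\[
\frac1{m_1}\sum_{i\in E_j(a_j)}\nu_i^j\log_+\frac{\nu_i^j}{\mu_i}\le\frac{2H(\nu^j)+4m}{m_1}.
\]
There are at most $m_1/4$ steps, so $I(\nu^j;Z)\le H_j/2+134m$. Lemma \ref{lem:information} now gives
\begin{equation}\label{eq:halving}
H_{j+1}\le\tfrac12H_j+134m+u\qquad(1\le j<J).
\end{equation}

\medskip\noindent\emph{Conclusion.}
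Since $2^J=\ell$, \eqref{eq:first} and \eqref{eq:halving} give $H_J\lesssim m+u$. Taking $f=\mathbf 1_E$ in \eqref{eq:rate} shows that $\nu^J(E)\le H(\nu^J)+(e-1)\mu(E)$ for every set $E$. Combining this with \eqref{eq:small} and \eqref{eq:retain}, we get
\[
y\le\E\,\nu^0(E_0(a_0))\le Jm_1+\E\,\nu^J(E_J(a_J))\le200m+H_J+4(e-1)m\lesssim m+u.\qedhere
\]
\end{proof}

\section{Final bounds}\label{sec:final}

We first prove both theorems with the random variance $W=\norm{\sum_i\nu_iA_i^2}$ on the right-hand side.

\begin{proposition}\label{prop:random}
Suppose that $\kappa=1$ and $\norm{A_i}\le1$. Let $L=\ell$ under Assumption \ref{ass:bernstein}, or $L=J^4$ under Assumption \ref{ass:chernoff}. Then for $u\ge1$, with probability at least $1-\frac12e^{-u}$,
\[
\norm S\lesssim\sqrt{L\chi(\sigma^2+W)}+L\chi+\sigma_*\sqrt u+u.
\]
\end{proposition}

\subsection{From nets to tail bounds}

Fix $u\ge1$, and let $k_0\ge0$ be the least integer with $2^{k_0}\ge u$. Call $k$ \emph{active} if $k\ge k_0$ and $2^k\le N$. Let $\cG_k$ be the set of positive multiples of $4^{-k}$ that are at most $4$. Let $\cF_k$ consist of the vectors $t^b$ with $b\in\cN_k$ and, when $k\ge1$, the vectors $[t^b-t^{b'}]_\tau$ with $b\in\cN_k$, $b'\in\cN_{k-1}$ and $\tau\in\cG_k$. Then $\log|\cF_k|\lesssim2^k$.

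Under either scalar assumption, Lemma \ref{lem:scalar} and a union bound give an event $\Omega_1$ of probability at least $1-\frac14e^{-u}$ on which $h([N])\lesssim N+u$ and
\begin{equation}\label{eq:omega}
\inner f{\nu-\mu}\lesssim2^{k/2}\norm f_\mu+2^k\norm f_\infty\qquad\text{for all }k\ge k_0\text{ and }f\in\cF_k.
\end{equation}

\begin{lemma}[Chaining]\label{lem:chaining}
Suppose that $\Omega_1$ occurs. Let $\rho\in\cD$, and let $(b_k)$ be its sequence from Lemma \ref{lem:nets}. Suppose that numbers $\tau_k\ge0$ satisfy $h\{i:|t_i^\rho-t_i^{b_k}|>\tau_k\}\lesssim2^k$ for every active $k$. Then
\[
\inner{t^\rho}{\nu-\mu}\lesssim\sigma\sqrt\chi+\sigma_*\sqrt u+u+\sum_{k\text{ active}}2^k\tau_k.
\]
\end{lemma}

\begin{proof}
For the remaining $k\ge k_0$, put $\tau_k=0$. The hypothesis holds for these $k$ too, because $h([N])\lesssim N+u\lesssim2^k$. Let $\bar\tau_k$ be the least element of $\cG_k$ that is at least $\min\{2,\max\{\tau_k,2^{-k/2}\varepsilon_k\}\}$. Then $\bar\tau_k\le2$, and Lemma \ref{lem:nets}(1) gives
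\begin{equation}\label{eq:taus}
\sum_{k\ge k_0}2^k\bar\tau_k\lesssim\sum_{k\text{ active}}2^k\tau_k+\sigma\sqrt\chi+1.
\end{equation}
Let $U_k=\{i:|t_i^\rho-t_i^{b_k}|>\bar\tau_k\}$. This set is empty if $\bar\tau_k=2$. Otherwise $\mu(U_k)\le\varepsilon_k^2/\bar\tau_k^2\le2^k$ and $h(U_k)\lesssim2^k$. In both cases $(\nu+\mu)(U_k)\lesssim2^k$.

Decompose
\[
t^\rho=t^{b_{k_0}}+\sum_{k>k_0}f_k+g,\qquad f_k=[t^{b_k}-t^{b_{k-1}}]_{\bar\tau_k+\bar\tau_{k-1}}\in\cF_k.
\]
We have $\norm{f_k}_\mu\le\varepsilon_{k-1}$ and $\norm{f_k}_\infty\le\bar\tau_k+\bar\tau_{k-1}$. So \eqref{eq:omega} gives
\[
\Big\langle t^{b_{k_0}}+\sum_{k>k_0}f_k,\ \nu-\mu\Big\rangle\lesssim\sigma_*\sqrt u+u+\sigma\sqrt\chi+\sum_{k\ge k_0}2^k\bar\tau_k.
\]

It remains to bound the remainder $g$. If $i$ lies in no $U_k$, then no truncation occurs in coordinate $i$, and $g_i=0$ because $\bar\tau_k\to0$. Otherwise, let $k$ be the first index with $i\in U_k$. If $k>k_0$, the series telescopes up to level $k-1$, so $|g_i|\le2\sum_{j\ge k-1}\bar\tau_j$. If $k=k_0$, then $|g_i|\le2+2\sum_{j\ge k_0}\bar\tau_j$. Exchanging the order of summation,
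\[
\inner g{\nu-\mu}\le\inner{|g|}{\nu+\mu}\lesssim2^{k_0}+\sum_{j\ge k_0}2^j\bar\tau_j.
\]
The lemma now follows from \eqref{eq:taus}.
\end{proof}

To choose the $\tau_k$, we discard the coordinates of largest variance. Given $\rho$, let $q_k$ be the least $q\ge0$ with $h\{i:w_i^\rho>q\}\le2^k$. Then $q_k>q$ exactly when $h\{i:w_i^\rho>q\}>2^k$. Hence
\begin{equation}\label{eq:quantiles}
\sum_{k\ge0}2^kq_k=\int_0^\infty\sum_{k\ge0}2^k\mathbf 1\{q_k>q\}\,dq\le2\int_0^\infty h\{i:w_i^\rho>q\}\,dq=2\inner{w^\rho}h\le2W.
\end{equation}

\subsection{Bernstein}

\begin{proof}[Proof of Proposition \ref{prop:random} under Assumption \ref{ass:bernstein}]
Work on $\Omega_1$ and fix $\rho\in\cD$. For active $k$, let $\tau_k=4\sqrt{\eta_kq_k}+12\eta_k$. By Lemma \ref{lem:nets}(3), $|t_i^\rho-t_i^{b_k}|>\tau_k$ implies $w_i^\rho>q_k$. So the hypothesis of Lemma \ref{lem:chaining} holds. By the Cauchy--Schwarz inequality, Lemma \ref{lem:nets}(3) and \eqref{eq:quantiles},
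\[
\sum_{k\text{ active}}2^k\tau_k\lesssim\sqrt{\ell\chi W}+\ell\chi.
\]
Lemma \ref{lem:chaining} and \eqref{eq:variational} finish the proof.
\end{proof}

\subsection{Chernoff}

We keep $b_k$ as the approximation at level $k$, but compare it with $\rho$ through the finer state $b_{k+J}$. The finer state is accurate in every coordinate, with no factor $\ell$ in the error. Lemma \ref{lem:exceptional} controls the coordinates on which the two states differ.

\begin{proof}[Proof of Proposition \ref{prop:random} under Assumption \ref{ass:chernoff}]
For each active $k$, apply Lemma \ref{lem:exceptional} with $m=2^k$ to every triple $(b,\theta,r)\in\cN_k\times\cG_k\times\cG_k$ that satisfies its hypotheses. The logarithm of the number of triples is $O(2^k)$. A union bound gives an event $\Omega_2$ of probability at least $1-\frac14e^{-u}$ on which
\begin{equation}\label{eq:omega2}
\max_{a\in\cK}\nu(E(a))\lesssim2^k
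\end{equation}
for all active $k$ and all such triples.

Work on $\Omega_1\cap\Omega_2$ and fix $\rho\in\cD$. For active $k$, define
\begin{align*}
r_k&=\eta_{k+J}+2^{-k}J^3(e_{k+J}-e_k),\quad\text{rounded up to a multiple of }4^{-k},\\
x_k&=q_k+\frac{\sigma^2}{\ell2^k}+r_k,\\
\theta_k&=\max\big\{2^{-k/2}\varepsilon_k,\ 16\sqrt{r_kx_k}\big\},\quad\text{rounded up to a multiple of }4^{-k}.
\end{align*}
We claim that $\tau_k=2\theta_k$ satisfies the hypothesis of Lemma \ref{lem:chaining}. This is trivial if $\theta_k\ge1$, so suppose that $\theta_k<1$.

We have $0<r_k\le\theta_k$, both numbers lie in $\cG_k$, and
\[
w:=\theta_k^2/r_k\ge256x_k\ge\frac{\sigma^2}{\ell2^k}.
\]
So \eqref{eq:omega2} applies to the triple $(b_k,\theta_k,r_k)$. The state $a=b_{k+J}$ lies in the corresponding set $\cK$, because parts (1) and (2) of Lemma \ref{lem:nets} give
\[
\norm{t^a-t^{b_k}}_\mu\le\varepsilon_k\le2^{k/2}\theta_k,\qquad D(a\Vert b_k)\le e_{k+J}-e_k\le2^kr_k/J^3.
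\]
Since $2^{k+J}\le N\ell$, part (3) applies at level $k+J$. For every $i$ with $w_i^\rho\le q_k$, it gives
\[
|t_i^\rho-t_i^a|\le4\sqrt{r_kq_k}+12r_k\le\theta_k,\qquad w_i^a\le2q_k+12r_k\le w.
\]
Therefore
\[
\{i:|t_i^\rho-t_i^{b_k}|>2\theta_k\}\subseteq\{i:w_i^\rho>q_k\}\cup E(a).
\]
Both sets on the right have $h$-mass $O(2^k)$, which proves the claim.

It remains to sum over the active $k$. Lemma \ref{lem:nets} gives $\sum_k2^k\eta_{k+J}\lesssim\chi$ and $\sum_k(e_{k+J}-e_k)\le J\chi$. There are $O(\ell)$ active levels. Together with \eqref{eq:quantiles}, this yields
\[
\sum_k2^kr_k\lesssim J^4\chi,\qquad\sum_k2^kx_k\lesssim W+\sigma^2+J^4\chi.
\]
By the Cauchy--Schwarz inequality,
\[
\sum_k2^k\theta_k\lesssim\sigma\sqrt\chi+\sqrt{J^4\chi(W+\sigma^2)}+J^4\chi.
\]
Lemma \ref{lem:chaining} and \eqref{eq:variational} finish the proof.
\end{proof}

\subsection{Removing the random variance}

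\begin{proof}[Proof of Theorems \ref{thm:chernoff} and \ref{thm:bernstein}]
Normalize so that $\kappa=R=1$. Apply Proposition \ref{prop:random} to the original $d\times d$ matrices $A_i$, and also to their squares. Since $A_i^4\preceq A_i^2$, the parameters $\sigma$, $\sigma_*$ and $W$ of the squares are at most $\sigma$, $\sigma$ and $W$, respectively. Both conclusions hold with probability at least $1-e^{-u}$. The second gives
\[
W\le\sigma^2+C\Big(\sqrt{L\chi(\sigma^2+W)}+L\chi+\sigma\sqrt u+u\Big),
\]
and hence $W\lesssim\sigma^2+L\chi+u$. Substituting this into the first gives
\[
\norm S\lesssim\sigma\sqrt{L\chi}+L\chi+\sigma_*\sqrt u+u.
\]
Finally, recall that $J\lesssim\log\log16N$ and $\ell\lesssim\log2N$, and undo the normalization.
\end{proof}

\section{An Application to Spectral Approximation and Cayley Graphs}\label{sec:application}

Covariance estimation, Hessian subsampling and sparsification all ask for a random subsum of positive semidefinite matrices that approximates the full sum in every direction. Theorem \ref{thm:chernoff} reduces this to a scalar property of the sampling scheme.

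\begin{theorem}[Spectral Approximation]\label{thm:approximation}
Let $\nu$ satisfy Assumption \ref{ass:chernoff}, and let $L=(\log\log16N)^4$. Let $B_1,\dots,B_N$ be positive semidefinite $d\times d$ matrices such that $\Sigma=\sum_i\mu_iB_i$ is invertible and $B_i\preceq R\Sigma$ for all $i$. There is an absolute constant $c>0$ such that, if $\varepsilon,\delta\in(0,1)$ and
\[
\kappa R\,\big(L\log2d+\log(1/\delta)\big)\le c\,\varepsilon^2,
\]
then $(1-\varepsilon)\Sigma\preceq\sum_i\nu_iB_i\preceq(1+\varepsilon)\Sigma$ with probability at least $1-\delta$.
\end{theorem}

\begin{proof}
The matrices $A_i=\Sigma^{-1/2}B_i\Sigma^{-1/2}$ satisfy $0\preceq A_i\preceq RI$ and $\sum_i\mu_iA_i=I$. Hence $\sigma_*^2\le\sigma^2\le R$. Apply Theorem \ref{thm:chernoff} with $u=1+\log(1/\delta)$.
\end{proof}

Apart from the factor $L$, this is the sufficient condition for independent sampling. The matrices may have any rank, as in the following dependent version of the Alon--Roichman theorem \cite{AR}.

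Let $G$ be a finite group with $|G|\ge2$. Choose $k$ uniformly distributed elements of $G$, with any joint law for which the vector $\nu$ of multiplicities satisfies Assumption \ref{ass:chernoff}. Let $T_g$ be the regular representation restricted to mean-zero functions, and put $A_g=(T_g+T_g^{-1})/2$. Then $\sum_g\mu_gA_g=0$, $R\le1$ and $\sigma^2\le k$. Fix $\varepsilon,\delta\in(0,1)$. By Theorem \ref{thm:chernoff}, with probability at least $1-\delta$, all nontrivial normalized eigenvalues of the Cayley graph are at most $\varepsilon$ in absolute value, provided that
\[
k\ge C\kappa\varepsilon^{-2}\big((\log\log16|G|)^4\log|G|+\log(1/\delta)\big).
\]

\section{Discussion}\label{sec:discussion}

We have shown that matrix concentration for dependent sums can be deduced from scalar concentration alone. The cost is at most polynomial in $\log\log N$ under the Chernoff bound, and polynomial in $\log N$ under the Bernstein bound.

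One might hope to deduce Theorem \ref{thm:chernoff} from a comparison of $\nu$ with an independent Poisson vector $\Pi$ of the same mean, valid for all convex functionals. The following example rules this out. Let $\mathcal U$ be the family of subspaces of dimension $j+1$ in $\mathbb F_2^{2j+1}$. Let $\zeta$ color the nonzero vectors independently and uniformly with $q$ colors. The coordinates are the pairs $(U,\zeta')$, where $U\in\mathcal U$ and $\zeta'$ is a coloring of $U\setminus\{0\}$. Let $\nu$ put mass $2^j/|\mathcal U|$ on each pair $(U,\zeta|_U)$. Each nonzero vector lies in at most a $2^{-j}$ fraction of $\mathcal U$, so Finner's inequality \cite{Finner} gives Assumption \ref{ass:chernoff} with $\kappa=1$.

Now let $\Phi(x)$ be the maximum, over all colorings of the nonzero vectors, of the total $x$-mass of the pairs consistent with that coloring. This functional is convex and positively homogeneous. We have $\Phi(\nu)=2^j$, and $\Phi(\mu)\to0$ as $q\to\infty$. Any two subspaces in $\mathcal U$ share a nonzero vector, so two points of $\Pi$ are consistent with probability at most $1/q$. Thus $\E\Phi(\Pi)\le1+4^j/q$. No constant can therefore compare $\E\Phi(\nu-\mu)$ with $\E\Phi(\Pi-\mu)$.

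Two questions remain. The first is whether Theorem \ref{thm:chernoff} holds with $L=1$. We have not tried to optimize the exponent $4$, but our argument loses a little in each of its $\log\log N$ rounds, so it cannot give a constant. The second is the correct power of $\log N$ under Assumption \ref{ass:bernstein}. Theorems \ref{thm:bernstein} and \ref{thm:lower} place it between $1/2$ and $1$.

\appendix

\section{Proofs for Section \ref{sec:results} (Main Results)}\label{app:results}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Let $k=2m^2$ and $n=cm^{3/2}$, where $c$ is small and $m$ is large enough that $n\ge1$. The coordinates are the pairs $(M,z)$, where $M$ is a matching with $m$ edges on $[k]$ and $z\in\{\pm1\}^M$. Thus $2^m\le N\le(2k^2)^m\le d^3$, where $d=k^m$. Let $\pi$ be the uniform law on these pairs.

For $x\in\{\pm1\}^k$, let $K(x,\cdot)$ be the law of $(M,z)$ when $M$ is uniform and $z_{ij}=x_ix_j$. Draw $x$ uniformly and put $\nu=nK(x,\cdot)$. The edges of $M$ are disjoint, so $\mu=n\pi$.

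\medskip\noindent\emph{The matrices.}
Let $e_1,\dots,e_k$ be the standard basis of $\R^k$, and set
\[
G=\sum_{\{i,j\}\in M}z_{ij}(e_ie_j^\top+e_je_i^\top).
\]
Let $G^{(l)}$ act as $G$ on the $l$th factor of $(\R^k)^{\otimes m}$, and let $A_{(M,z)}=\operatorname{sgn}(\sum_{l\le m}G^{(l)})$, with $\operatorname{sgn}0=0$. Then $R\le1$ and $\sigma^2\le n$. The matrices have mean zero under $\pi$, by the symmetry $z\mapsto-z$.

Suppose that $z_{ij}=x_ix_j$ on $M$. The unit vector $\psi=x/\sqrt k$ is then the sum of an eigenvector of $G$ with eigenvalue $1$ and squared length $2m/k=1/m$, and a vector in the kernel of $G$. Hence
\[
\inner{\psi^{\otimes m}}{A_{(M,z)}\psi^{\otimes m}}=1-(1-1/m)^m\ge\tfrac12.
\]
Averaging over $M$ gives $\norm S\ge n/2$.

\medskip\noindent\emph{The scalar inequality.}
Let $\norm f_\infty\le1$, and let $s_f\le1$ be the standard deviation of $f$ under $\pi$. Put $Y=\inner f{\nu-\mu}$, so that $\E Y=0$ and $|Y|\le2n$. Expanding each $f(M,\cdot)$ in Walsh characters gives $Y=n\sum_{j=1}^mg_j(x)$, where $g_j$ is a homogeneous Walsh polynomial of degree $2j$.

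A fixed set of size $2j$ is a union of edges of $M$ with probability
\[
p_j=\binom mj\Big/\binom k{2j}\le\Big(\frac{em}j\Big)^j\Big(\frac{2j}k\Big)^{2j}=\Big(\frac{ej}{m^3}\Big)^j.
\]
Each Walsh coefficient of $g_j$ is an average over $M$ that is supported on an event of probability $p_j$. The Cauchy--Schwarz inequality and Parseval's identity therefore give $\norm{g_j}_2\le\sqrt{p_j}\,s_f$. By the Bonami--Beckner inequality \cite[Theorem 9.21]{ODonnell}, $\norm{g_j}_q\le(q-1)^j\norm{g_j}_2$ for $q\ge2$.

Let $\Omega$ be an event of probability at least $e^{-s}$. H\"older's inequality with $q=2+s/j$ gives
\[
\E[|g_j|\mid\Omega]\le e^{s/q}\norm{g_j}_q\le\beta_j^{\,j},\qquad\beta_j=e^{3/2}m^{-3/2}\big(\sqrt j+s/\sqrt j\big).
\]
Suppose that $s\le8n$. If $c$ is small and $m$ is large, then $\beta_j\le1/2$ for all $j\le m$. Also $\beta_j\le j\beta_1$, so $\sum_j\beta_j^{\,j}\le4\beta_1$. For small $c$ we conclude that
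\[
\E[|Y|\mid\Omega]\le4e^{3/2}c(1+s)\le(1+s)/4.
\]
It follows that $\Pr(|Y|>(1+s)/4)\le e^{-s}$ for $0\le s\le8n$. The same bound holds for larger $s$, because $|Y|\le2n$. Consequently $\E e^{2|Y|}\le2\sqrt e\le4$.

Summing the series in the same way, with $q=4$, gives
\[
\norm Y_4\le ns_f\sum_{j=1}^m\big(3\sqrt{ej}\,m^{-3/2}\big)^j\le12\sqrt e\,c\,s_f\le s_f.
\]
Therefore
\[
\E e^Y\le1+\tfrac12\E\big[Y^2e^{|Y|}\big]\le1+\tfrac12\norm Y_4^2\big(\E e^{2|Y|}\big)^{1/2}\le1+s_f^2\le\exp(\norm f_\mu^2).
\]
This is Assumption \ref{ass:bernstein} with $\kappa=1$.

\medskip\noindent\emph{The bound on $L$.}
Taking $u=1$ in \eqref{eq:main} gives $n\lesssim\sqrt{nL\log2d}+L\log2d+\sqrt n+1$. For large $m$, this forces $L\log2d\gtrsim n$, and so $L\gtrsim\sqrt m/\log m$. Since $m\lesssim\log N\lesssim m\log m$, the stated bound follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:contraction}]
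Let $\mu=PK$. Using the Gibbs variational principle twice,
\begin{align*}
\log\E e^{\inner f\nu/\kappa}&=\max_Q\Big\{\frac{\inner f{QK}}\kappa-\KL(Q\Vert P)\Big\}\le\frac1\kappa\max_Q\big\{\inner f{QK}-\KL(QK\Vert\mu)\big\}\\
&\le\frac1\kappa\log\inner{e^f}\mu\le\frac1\kappa\inner{e^f-1}\mu.
\end{align*}
For a random set, take $K(U,\cdot)=\mathbf 1_U/k$. Multiplying $\nu$ by $k$ multiplies the parameter in Assumption \ref{ass:chernoff} by $k$, which turns $\kappa/k$ into $\kappa$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:markov}]
Take $\nu_{(j,x)}=\mathbf 1\{s_j=x\}$ and $A_{(j,x)}=F_j(x)$, so that $N=n|\cX|$. Write $f_j=f_{(j,\cdot)}$.

For (1), we use the scalar Bernstein inequality for Markov chains, in the form given by the case $d=1$ of \cite{NSW}; see also \cite{JSF}. For centered functions $g_j$ bounded by $M$, and for $0<\theta<\log(1/\lambda)/M$, it states that
\[
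\log\E e^{\theta\sum_jg_j(s_j)}\le\frac{\sum_j\E_\pi g_j^2}{M^2}\Big(e^{M\theta}-1-M\theta+\frac{\lambda(e^{M\theta}-1)^2}{1-\lambda e^{M\theta}}\Big).
\]
Let $\norm f_\infty\le1$, and take $g_j=f_j-\E_\pi f_j$, $M=2$ and $\theta=1/\kappa=(1-\lambda)/20$. The right-hand side is at most $3\theta^2\norm f_\mu^2/(1-\lambda)\le\norm f_\mu^2/\kappa$. So Assumption \ref{ass:bernstein} holds.

For (2), let $\varphi_j=e^{f_j/\kappa}$, $\psi_{n+1}=1$ and $\psi_j=\varphi_j\cdot P\psi_{j+1}$. H\"older's inequality in $L^p(\pi)$ gives
\[
\norm{\psi_j}_p\le\norm{\varphi_j}_\kappa\norm{P\psi_{j+1}}_q\le\norm{\varphi_j}_\kappa\norm{\psi_{j+1}}_p.
\]
Hence
\[
\E e^{\inner f\nu/\kappa}=\E_\pi\psi_1\le\prod_j\big(\E_\pi e^{f_j}\big)^{1/\kappa}\le\exp\big(\inner{e^f-1}\mu/\kappa\big).
\]
So Assumption \ref{ass:chernoff} holds.
\end{proof}

\section{Proofs for Section \ref{sec:preliminaries} (Preliminaries)}\label{app:preliminaries}

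\begin{proof}[Proof of Lemma \ref{lem:entropy}]
For (1), we may assume that $\tr(a-b)B\ge\delta$, after replacing $B$ by $-B$ if necessary. Let $s\ge0$. The Gibbs variational principle and the Golden--Thompson inequality give
\[
D(a\Vert b)\ge s\tr(aB)-\log\tr(be^{sB})\ge s\delta-(e^s-1-s)x.
\]
The last step uses $\log y\le y-1$ and $e^{sB}\preceq I+sB+(e^s-1-s)B^2$. Taking $s=\log(1+\delta/x)$ gives
\[
D(a\Vert b)\ge(x+\delta)\log(1+\delta/x)-\delta.
\]
Both claimed inequalities now follow from $\log(1+y)\ge2y/(2+y)$ for $y\ge0$.

For (2), the derivative of $D(\cdot\Vert b)$ at $b'$ in the direction $a-b'$ is nonnegative. This derivative equals
\[
\tr(a-b')(\log b'-\log b)=D(a\Vert b)-D(a\Vert b')-D(b'\Vert b).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:scalar}]
For the first bound, apply Markov's inequality to $\exp\inner{\theta f}{\nu-\mu}$ with $\theta=\min\{\sqrt s/\norm f_\mu,\ 1/\norm f_\infty\}$. For the second, note that $h([N])=\max_U(\nu(U)-2\mu(U))$. Taking $f=\frac12\mathbf 1_U$ in Assumption \ref{ass:bernstein} gives
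\[
\E e^{h([N])/2}\le\sum_{U\subseteq[N]}e^{\mu(U)/4-\mu(U)/2}\le e^N.
\]
Markov's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:information}]
The first claim is Jensen's inequality. For the second, let $P$ be the law of $\xi$, and let $P_z$ be its law given $Z=z$. The Donsker--Varadhan inequality gives, for every $f$,
\[
\KL(P_z\Vert P)\ge\inner f{\E[\xi\mid Z=z]}-\log\E e^{\inner f\xi}\ge\inner f{\E[\xi\mid Z=z]}-\inner{e^f-1}\mu-u.
\]
Take the supremum over $f$, use \eqref{eq:rate}, and average over $z$.
\end{proof}

\end{document}
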